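\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\Ch}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathcal X}
\newcommand{\PP}{\mathcal P}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\id}{\mathrm{id}}

\title[Transverse flags and the assembly map]
{Amenability on Transverse Flags and the Twisted Baum--Connes Assembly Map}
\author{Claude}
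\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}Abstract\end{center}

We prove that a Hausdorff \'etale Lie groupoid acts amenably on its bundle of
frames, or of flags, if and only if its holonomy near the identity is amenable.
This extends Zimmer's criterion from subgroups of Lie groups to smooth holonomy
preserving no geometric structure. It applies in particular to every locally
discrete foliation with Hausdorff holonomy groupoid. For such a foliation of
codimension $q$ the twisted $C^*$-algebras are exact, and the Baum--Connes
conjecture with coefficients follows from the same conjecture for $GL_q(\R)$.
Hence it holds, with all twistings, in real or complex codimension at most two.
We also show that a countable group of diffeomorphisms of a closed manifold is
exact as soon as the subgroups generated by its locally small elements are.

\section{Introduction}

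The twisted $K$-theory of a non proper Lie groupoid is defined analytically, and
the main way to understand it is through an assembly map. B\'arcenas, Carrillo
Rouse and Vel\'asquez \cite{BCV} propose to carry multiplicative structures along
such a map. This leads them to ask for groupoids whose assembly map is bijective
for \emph{every} twisting. The class they point to is that of groupoids with the
Haagerup property, treated by Tu \cite{Tu2}. Some restriction is needed, since the
conjecture fails for certain groupoids \cite{HLS} and even for certain discrete
groups \cite{OAI}. For foliations, the setting of Connes' original conjecture
\cite{Co1}, the difficulty is that holonomy takes values in the infinite
dimensional group of germs of diffeomorphisms, which has neither a Haar measure
nor a Dirac element.

For a Lie group the basic tool is an amenable action. A discrete subgroup of
$SL_{q+1}(\R)$ acts amenably on the variety of flags. More generally, a countable
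subgroup of a connected Lie group acts amenably on that Lie group exactly when the
identity component of its closure is solvable. This was conjectured by Connes and
Sullivan, and proved by Carri\`ere and Ghys \cite{CG} for $SL_2(\R)$ and by Zimmer
\cite{Zi} in general. In other words, amenability is decided by the elements close
to the identity. We show that this principle holds for arbitrary smooth holonomy.

Let $\G\rightrightarrows T$ be a Hausdorff \'etale Lie groupoid, for instance a
Hausdorff holonomy groupoid restricted to a complete transversal. It acts by its
derivative on the bundle $\Fr$ of frames of $T$ and on the bundle $\Fl$ of full
flags. We call $\G$ \emph{locally discrete} if no sequence of non trivial holonomy
maps, defined on a fixed open set, converges to the identity in the $C^\infty$
topology. More generally, $\G$ has \emph{amenable small holonomy} if the maps
close to the identity on a fixed ball form an amenable groupoid. The precise
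definitions are \ref{def:small} and \ref{def:discrete} below. Our main theorem is
the following.

\begin{theorem}\label{thm:A}
For any Hausdorff \'etale Lie groupoid $\G$ the following are equivalent.
\begin{enumerate}[\rm(i)]
\item $\G$ has amenable small holonomy.
\item $\G\ltimes\Fr$ is amenable.
\item $\G\ltimes\Fl$ is amenable.
\end{enumerate}
They hold whenever $\G$ is locally discrete.
\end{theorem}

No invariant measure, expansion, compact generation or bound on the codimension is
assumed. The proof has three ingredients.
\begin{enumerate}
\item Probability measures on a group of $C^\infty$ diffeomorphisms which are
almost invariant, in total variation, under a given bounded set of small
diffeomorphisms, proposition \ref{prop:measure}.
\item A random chart attached almost equivariantly to each frame, proposition
\ref{prop:charts}. In rescaled charts an arrow becomes a small diffeomorphism, so
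(1) applies.
\item The groupoid of charts, section \ref{sec:charts}. An arrow which carries one
chart to another extends to a whole ball, and there only the small holonomy
matters.
\end{enumerate}

Theorem \ref{thm:A} separates the assembly map of a foliation into an amenable
part and a linear part. Below a twisting is a class $\alpha\in H^1(G;PU(H))$, and
the assembly map is the analytic one of \cite{Tu3}.

\begin{theorem}\label{thm:B}
Let $G$ be the holonomy groupoid of a smooth foliation of codimension $q$. Suppose
that $G$ is Hausdorff and that its restriction to a complete transversal is
locally discrete, or more generally has amenable small holonomy.
\begin{enumerate}[\rm(1)]
\item The algebra $C^*_r(G,\alpha)$ is exact for every twisting $\alpha$, and the
assembly map is split injective for all coefficients.
\item Suppose that the holonomy preserves a reduction of the normal bundle to a
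closed subgroup $S\subset GL_q(\R)$ with finitely many components. If $S$
satisfies the Baum--Connes conjecture with coefficients, so does $G$.
\item In particular $G$ satisfies the conjecture with coefficients, and
\[
\mu_\alpha:K^{top}_*(G,\alpha)\longrightarrow K_*(C^*_r(G,\alpha))
\]
is an isomorphism for every $\alpha$, in each of the following cases: $q\le2$; the
foliation is transversely holomorphic of complex codimension at most $2$; it is
transversely conformal; $q=3$ and the holonomy preserves a transverse line field
or plane field.
\end{enumerate}
\end{theorem}

The same method gives a statement about groups. Let a countable group $\Gamma$ act
smoothly on a manifold $T$. For $U\subset T$ open and a neighbourhood $\U$ of the
inclusion in $C^\infty(U,T)$, put
\begin{equation}\label{eq:GammaU}
\Gamma_\U:=\langle\,\gamma\in\Gamma:\ \gamma|_U\in\U\,\rangle .
\end{equation}
We say that \emph{the small subgroups are amenable} (resp.\ \emph{exact}) if for
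every non empty open $U$ there is a $\U$ with $\Gamma_\U$ amenable (resp.\ exact).

\begin{theorem}\label{thm:C}
Let a countable group $\Gamma$ act smoothly on a closed manifold.
\begin{enumerate}[\rm(1)]
\item If the small subgroups are amenable, the action on $\Fl$ is amenable.
\item $\Gamma$ is exact if and only if the small subgroups are exact.
\end{enumerate}
In particular every locally discrete group of diffeomorphisms of a closed manifold
is exact.
\end{theorem}

We now place these results among earlier ones. Linear groups are exact by
Guentner, Higson and Weinberger \cite{GHW}, and theorem \ref{thm:C} is a non
linear counterpart of the discrete case of their theorem. For groups of
diffeomorphisms, Gong, Wu and Yu \cite{GWY} and Deng and Tian \cite{DT} prove
forms of the strong Novikov conjecture under discreteness conditions of a
different, global kind. Those results concern injectivity of assembly, whereas
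theorem \ref{thm:B} also gives surjectivity. Passing to a bundle of transverse
frames or metrics is an idea of Connes \cite{Co2}, and the role of maps close to
the identity in pseudogroups goes back to Ghys \cite{Gh}. Quasi-invariant measures
on groups of diffeomorphisms of finite regularity are due to Shavgulidze
\cite{Sh1}, who also proposed to apply them to the amenability of discrete
subgroups in dimension one \cite{Sh2}. We use none of his results. We need
measures carried by $C^\infty$ maps, and we construct them by an iteration of
Nash--Moser type.

We do not prove the conjecture for all Hausdorff foliations. Section
\ref{sec:limits} explains what stands in the way of removing the hypotheses on
the small holonomy and on the codimension. Nor do we compare the analytic assembly
map with the geometric one of \cite{CW} used in \cite{BCV}.

\section{Preliminaries on groupoids}

Manifolds are smooth, Hausdorff and second countable, and coefficient algebras are
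separable. Throughout, $\G\rightrightarrows T$ is a Hausdorff \'etale Lie groupoid
with source $s$ and range $r$, and $q=\dim T\geq1$. We write $\G^x=r^{-1}(x)$. For
a $\G$-space $\pi:Y\to T$, the arrow $(\gamma,y)$ of $\G\ltimes Y$ goes from $y$
to $\gamma y$, and we identify the range fibre over $y$ with $\G^{\pi(y)}$.

A frame at $x$ is a linear isomorphism $p:\R^q\to T_xT$. The actions of $\G$ and
$GL_q(\R)$ on $\Fr$ commute, and $\Fl$ is the quotient of $\Fr$ by the upper
triangular group.

\subsection{Amenability}

Let $\K$ be a standard Borel groupoid with countable fibres. By a \emph{family} on
$\K$ we mean a Borel assignment $x\mapsto\nu^x$ of a probability measure on each
$\K^x$. Its defect at an arrow $a$ is
\[
\partial\nu(a):=\|a\,\nu^{s(a)}-\nu^{r(a)}\|,
\]
in total variation norm. We call $\K$ \emph{Borel amenable} if it has families
$\nu_n$ with $\partial\nu_n(a)\to0$ for every $a$. The Borel choices made below
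are all provided by the Lusin--Novikov theorem \cite[18.10]{Ke}.

\begin{proposition}[Anantharaman-Delaroche and Renault \cite{ADR}]\label{prop:ADR}
For a second countable, locally compact, Hausdorff \'etale groupoid $\K$ the
following are equivalent.
\begin{enumerate}[\rm(a)]
\item $\K$ is topologically amenable.
\item For every compact $K\subset\K$ and $\eta>0$ there is a family with
$\partial\nu\le\eta$ on $K$.
\item For every compact $K\subset\K$, probability measure $\mu$ on $K$ and
$\eta>0$ there is a family with $\int\partial\nu\,d\mu\le\eta$.
\end{enumerate}
\end{proposition}

Indeed, (a)$\Rightarrow$(b)$\Rightarrow$(c) are immediate. Condition (c) gives
Reiter's condition for every quasi-invariant measure, that is, measurewise
amenability. For \'etale groupoids this implies (a) by \cite[Theorem 3.3.7]{ADR}.
Note that (b) implies Borel amenability.

\subsection{The groupoid of charts}\label{sec:charts}

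Let $B\subset\R^q$ be the closed ball of radius $1/4$ about the origin. For a
$q$-manifold $N$ let $\Ch(N)$ be the Polish space of smooth immersions $B\to N$,
with the $C^\infty$ topology. We call its elements \emph{charts}. Pointwise
operations define a groupoid
\[
\Ch(\G)\rightrightarrows\Ch(T).
\]
The maps $s,r:\G\to T$ are local diffeomorphisms, $\G$ is Hausdorff and $B$ is
connected. So we have uniqueness of lifts: \emph{two arrows of $\Ch(\G)$ with the
same source, or the same range, which agree at one point of $B$ are equal.} In
particular the fibres of $\Ch(\G)$ are countable. For $V\subset\Ch(T)$ let
$\Ch(\G)|_V$ be the groupoid of arrows with source and range in $V$.

\begin{definition}\label{def:small}
$\G$ has \emph{amenable small holonomy} if every chart of $T$ has an open
neighbourhood $V$ such that $\Ch(\G)|_V$ is Borel amenable.
\end{definition}

We give $C^\infty(U,T)$ the topology of uniform convergence of all derivatives on
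compact sets.

\begin{definition}\label{def:discrete}
$\G$ is \emph{locally discrete} if the following holds for every connected open
$U\subset T$. If $\sigma_n:U\to\G$ are sections of $s$ and $r\circ\sigma_n$
converges to the inclusion in $C^\infty(U,T)$, then $\sigma_n$ is the unit section
for all large $n$. A group action is locally discrete if $\Gamma\ltimes T$ is.
\end{definition}

The next lemma explains the word ``small''.

\begin{lemma}\label{lem:small}
For every $h\in\Ch(T)$ there is a non empty connected open $U\subset T$ with the
following property. Given a neighbourhood $\U$ of the inclusion in
$C^\infty(U,T)$, there is an open $V\ni h$ such that every $a\in\Ch(\G)|_V$
determines a section $\sigma_a:U\to a(B)\subset\G$ of $s$ with
$r\circ\sigma_a\in\U$.
\end{lemma}

\begin{proof}
Choose a closed ball $W\subset B$ on which $h$ is an embedding, and an open ball
$U$ whose closure lies in the image of the interior of $W$. If $s(a)$ is close to
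$h$, then $s(a)|_W$ is an embedding whose image contains $\overline U$. Put
$\sigma_a=a\circ(s(a)|_W)^{-1}$ on $U$. Then
$r\circ\sigma_a=r(a)\circ(s(a)|_W)^{-1}$ tends to the inclusion as $s(a)$ and
$r(a)$ tend to $h$.
\end{proof}

\begin{lemma}\label{lem:examples}
$\G$ has amenable small holonomy in each of the following cases.
\begin{enumerate}[\rm(1)]
\item $\G$ is locally discrete.
\item $\G=\Gamma\ltimes T$ and the small subgroups are amenable.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $h$ and take $U$ from lemma \ref{lem:small}. In case (1) we can choose $\U$ so
that $r\circ\sigma\in\U$ only for the unit section $\sigma$. By uniqueness of
lifts, $\Ch(\G)|_V$ then consists of units.

In case (2) we have $\Ch(\G)=\Gamma\ltimes\Ch(T)$. Choose $\U$ with
$\Lambda=\Gamma_\U$ amenable. Then $\Ch(\G)|_V=(\Lambda\ltimes\Ch(T))|_V$. Choose
a Borel map $\ell:\Lambda V\to\Lambda$ with $\ell(h')^{-1}h'\in V$ for all $h'$,
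and probability measures $\varphi_n$ on $\Lambda$ with
$\|\gamma\varphi_n-\varphi_n\|\to0$ for all $\gamma\in\Lambda$. For $h'\in V$ let
$\lambda_n^{h'}$ be the image of $\varphi_n$ under $g\mapsto g\,\ell(g^{-1}h')$.
This element of $\Lambda$ labels an arrow from a point of $V$ to $h'$. Since
\[
\gamma\cdot g\,\ell(g^{-1}h')=(\gamma g)\,\ell\big((\gamma g)^{-1}\gamma h'\big),
\]
we get $\partial\lambda_n(\gamma,h')\le\|\gamma\varphi_n-\varphi_n\|$.
\end{proof}

\begin{lemma}\label{lem:glue}
$\G$ has amenable small holonomy if and only if $\Ch(\G)$ is Borel amenable.
\end{lemma}

\begin{proof}
If $\Ch(\G)$ is Borel amenable, take $V=\Ch(T)$. Conversely, cover $\Ch(T)$ by open
sets $V_1,V_2,\dots$ such that $\Ch(\G)|_{V_i}$ has families $\lambda_{i,n}$ with
defect tending to zero. Let $i(h)$ be the least $i$ for which $V_i$ meets the orbit
of $h$. Choose in a Borel way an arrow $\tau(h)$ with range $h$ and source in
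$V_{i(h)}$, and put
\[
\lambda_n^h:=\tau(h)\,\lambda_{i(h),n}^{s(\tau(h))}.
\]
If $a$ goes from $h$ to $h'$, then $i(h)=i(h')=:i$ and
$\partial\lambda_n(a)=\partial\lambda_{i,n}(\tau(h')^{-1}a\,\tau(h))\to0$.
\end{proof}

\section{Almost invariant measures on diffeomorphisms}

Let $\X$ be the Fr\'echet space of smooth $\Z^q$-periodic maps $\R^q\to\R^q$, with
the norms $\|u\|_r=\max_{i\le r}\sup\|D^iu\|$. A subset of $\X$ is \emph{bounded}
if it is bounded in each of these norms. Write $[u]=\id+u$. This is a
diffeomorphism of $\R^q$ if $\|u\|_1\le1/2$. Let $\D$ be the group of all
diffeomorphisms of the form $[u]$, with the $C^\infty$ topology, and let
$\D_t=\{k\in\D:\|k-\id\|_0\le t\}$. For a measure $m$ on $\D$ we denote by
$[v]_*m$ its image under $k\mapsto[v]\circ k$.

\begin{proposition}\label{prop:measure}
For every $\eta\in(0,1)$ there is $\delta\in(0,1/10)$ with the following property.
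Let $E\subset\X$ be bounded, with $\|v\|_{q+5}\le\delta$ for all $v\in E$. Then
there is a Borel probability measure $m$ on $\D$, carried by $\D_{1/10}$, such that
\[
\|[v]_*m-m\|\le2\eta\qquad\text{for all }v\in E.
\]
\end{proposition}

The measure will be the law of an infinite product $[u_1]\circ[u_2]\circ\cdots$ of
independent random trigonometric polynomials. When $[v]$ is moved past $[u_1]$,
its low frequencies change the law of $u_1$ only slightly. What is left of $[v]$
is much smaller, and is then moved past $[u_2]$, and so on.

\subsection{Estimates}

In this section $C_r$ denotes a constant depending only on $r$ and $q$, which may
increase from line to line. We use the standard tame estimates for products,
compositions and inverses, see \cite[Appendix A]{Ho} or \cite[II.2]{Ha}. For
$r\ge1$ and $\|u\|_1\le1/2$ they read
\begin{gather}
\|Aw\|_r\le C_r(\|A\|_0\|w\|_r+\|A\|_r\|w\|_0),\notag\\
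\|v\circ[u]\|_r\le C_r(\|v\|_r+\|v\|_1\|u\|_r),\qquad
\|[u]^{-1}-\id\|_r\le C_r\|u\|_r.\label{eq:tame}
\end{gather}

\begin{lemma}\label{lem:error}
Suppose $\|u\|_2\le1/4$ and $\|w\|_1\le1/4$, and define $v'\in\X$ by
$[u+w]=[u]\circ[v']$. Then
\[
\|v'\|_1\le C_1\|w\|_1,\qquad
\|v'\|_r\le C_r(\|w\|_r+\|w\|_0\|u\|_{r+1})\quad(r\ge1).
\]
\end{lemma}

\begin{proof}
We have $v'=Aw$ with $A=\int_0^1D([u]^{-1})\circ[u+tw]\,dt$. Here $\|A\|_0\le2$,
and \eqref{eq:tame} gives $\|A\|_r\le C_r(1+\|u\|_{r+1}+\|w\|_r)$. The product
estimate gives the second inequality, and its case $r=1$ gives the first.
\end{proof}

For $j\ge1$ put $N_j=2^{j^2}$. Let $F_j\subset\X$ be the space of trigonometric
polynomials with frequencies in $[-N_j,N_j]^q$. Its dimension $d_j$ is at most
$q(3N_j)^q$. Let $S_j:\X\to F_j$ be the Fourier multiplier $\psi(\xi/N_j)$, where
$\psi$ is smooth, even, real, supported in $[-1,1]^q$ and equal to $1$ near $0$.
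There is a constant $L\ge1$, depending only on $q$, such that
\begin{equation}\label{eq:smooth}
\begin{gathered}
\|S_jg\|_r\le L\|g\|_r\quad(r\ge0),\qquad
\|g-S_jg\|_1\le C_rN_j^{1-r}\|g\|_r\quad(r\ge1),\\
\|u\|_r\le C_rN_j^r\|u\|_0\quad(u\in F_j).
\end{gathered}
\end{equation}

\subsection{Proof of proposition \ref{prop:measure}}

{\bf I. The iteration.} We define bounded sets $E_j\subset\X$ inductively, with
$E_1=E$, which we may assume non empty. Given $E_j$, put
\[
M_j(r)=\sup_{v\in E_j}\|v\|_r,\qquad \varepsilon_j=M_j(1),\qquad
a_j=2^{j+1}\eta^{-1}Ld_j\,\varepsilon_j,
\]
and let $B_j=\{u\in F_j:\|u\|_0\le a_j\}$. Assume for the moment that
\begin{equation}\tag{$H_j$}
N_j^3a_j\le c,
\end{equation}
where $c\in(0,1)$ is a small constant depending only on $q$. For $v\in E_j$ and
$u\in B_j$ put
\[
g=v\circ[u],\qquad u'=u+S_jg,\qquad w=g-S_jg .
\]
Then $\|u'\|_0\le a_j+L\varepsilon_j\le2a_j$. By \eqref{eq:smooth} and $(H_j)$, we
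can fix $c$ so that
\begin{equation}\label{eq:small}
\|u\|_2,\ \|u'\|_2\le2^{-j}/20,\qquad\|w\|_1\le2(1+L)\varepsilon_j\le1/4.
\end{equation}
We have $[v]\circ[u]=[u+g]=[u'+w]$. So there is a unique $v'\in\X$ with
\begin{equation}\label{eq:commute}
[v]\circ[u]=[u']\circ[v'].
\end{equation}
Let $E_{j+1}$ be the set of all $v'$ obtained in this way.

\smallskip
{\bf II. Convergence.} For $r\ge1$ put
$X_j(r)=M_j(r)+N_j^{r+1}a_j\varepsilon_j$. By \eqref{eq:tame} and
\eqref{eq:smooth},
\[
\|g\|_r\le C_rX_j(r),\qquad\|w\|_0\le(1+L)\varepsilon_j,\qquad
\|u'\|_{r+1}\le C_rN_j^{r+1}a_j .
\]
Lemma \ref{lem:error} and \eqref{eq:smooth} therefore give
\begin{equation}\label{eq:rec}
M_{j+1}(r)\le C_rX_j(r),\qquad\varepsilon_{j+1}\le C_rN_j^{1-r}X_j(r).
\end{equation}
If $(H_{j+1})$ holds as well, then
\[
N_{j+1}^{r+1}a_{j+1}\varepsilon_{j+1}
\le C_r\,N_{j+1}^{-1}(N_{j+1}/N_j)^{r-1}X_j(r)\le C_rX_j(r),
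\]
because $N_{j+1}/N_j=2^{2j+1}$ and $N_{j+1}=2^{(j+1)^2}$. Thus
$X_{j+1}(r)\le C_rX_j(r)$. Also $X_1(r)\le C_rM_1(r)$ under $(H_1)$. Hence
$(H_1),\dots,(H_j)$ imply
\[
\varepsilon_{j+1}\le C_r^{\,j+1}N_j^{1-r}M_1(r)\qquad\text{for every }r\ge1.
\]
Given an integer $l\ge0$, take $r=l+q+2$. We obtain
\begin{equation}\label{eq:decay}
N_{j+1}^la_{j+1}\le\eta^{-1}C_r^{\,j+1}\,2^{(2j+1)(l+q)-j^2}M_1(r)
\le\eta^{-1}C'_l\,M_1(l+q+2),
\end{equation}
where $C'_l$ depends only on $l$ and $q$.

Choose $\delta$, depending only on $\eta$ and $q$, so small that $(H_1)$ holds and
$C'_3\delta\le c\eta$. Then \eqref{eq:decay} with $l=3$ proves all the $(H_j)$ by
induction. So \eqref{eq:decay} holds for all $j$ and $l$. Since $E$ is bounded,
$a_j=O(N_j^{-l})$ for every $l$. By \eqref{eq:smooth},
\begin{equation}\label{eq:sum}
\sum_j\sup\{\|u\|_r:u\in2B_j\}<\infty\qquad\text{for every }r.
\end{equation}

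Let $u_j\in2B_j$ for $j\ge1$. The maps $[u_1]\circ\dots\circ[u_n]$ converge
uniformly. By the chain rule and \eqref{eq:sum}, their differences from the
identity stay bounded in every $C^r$ norm. So they converge in $C^\infty$ to a map
$\Pi(u_1,u_2,\dots)$. As in \eqref{eq:small} we have $\|u_j\|_1\le2^{-j}/20$, so
the limit is within $1/10$ of the identity in the $C^1$ norm. We have thus defined
a Borel map $\Pi:\prod_j2B_j\to\D_{1/10}$.

Let $m_j$ be normalized Lebesgue measure on $B_j$, or the Dirac mass if $a_j=0$.
We define
\[
m:=\Pi_*\Big(\bigotimes_jm_j\Big).
\]

\smallskip
{\bf III. One factor.} Let $v\in E_j$ and $\kappa=L\varepsilon_j$. Suppose
$\kappa>0$, and consider
\[
\Psi_v:F_j\to F_j,\qquad\Psi_v(u)=u+S_j(v\circ(\id+u)).
\]
For the norm $\|\cdot\|_0$, the map $\Psi_v-\id$ is bounded by $\kappa$ and is
$\kappa$-Lipschitz, and $\kappa<a_j<1$. So $\Psi_v$ is a diffeomorphism of $F_j$
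with Jacobian at most $(1+\kappa)^{d_j}$, and $\Psi_v(B_j)$ contains the ball
$B'_j$ of radius $a_j-\kappa$. It follows that
\begin{equation}\label{eq:dominate}
(\Psi_v)_*m_j\ \ge\ \theta_j:=(1+\kappa)^{-d_j}\,m_j|_{B'_j}.
\end{equation}
The measure $\theta_j$ does not depend on $v$, it satisfies $\theta_j\le m_j$, and
its mass is
\[
(1+\kappa)^{-d_j}(1-\kappa/a_j)^{d_j}\ge1-2d_j\kappa/a_j=1-2^{-j}\eta .
\]
If $\kappa=0$, the same conclusions hold with $\theta_j=m_j$.

\smallskip
{\bf IV. The product.} Fix $v=v_1\in E$ and let $u_1,u_2,\dots$ be independent,
with laws $m_1,m_2,\dots$. Repeated use of \eqref{eq:commute} gives $v_j\in E_j$
and $u'_j=\Psi_{v_j}(u_j)\in2B_j$ with
\[
[v]\circ[u_1]\circ\dots\circ[u_n]=[u'_1]\circ\dots\circ[u'_n]\circ[v_{n+1}].
\]
Since $\varepsilon_n\to0$, we get
$[v]\circ\Pi(u_1,u_2,\dots)=\Pi(u'_1,u'_2,\dots)$.

The variables $u_1,\dots,u_{j-1}$ determine $u'_1,\dots,u'_{j-1}$ and $v_j$.
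Conditionally on them, the law of $u'_j$ dominates $\theta_j$ by
\eqref{eq:dominate}. By induction the law of $(u'_1,\dots,u'_n)$ dominates
$\theta_1\otimes\dots\otimes\theta_n$. So the law of the whole sequence dominates
$\theta=\bigotimes_j\theta_j$, which has mass at least $1-\eta$. The measure
$\bigotimes_jm_j$ also dominates $\theta$. Thus the probability measures $[v]_*m$
and $m$ both dominate $\Pi_*\theta$, and $\|[v]_*m-m\|\le2\eta$. \qed

\section{Amenability on frames and flags}

\subsection{Random charts}

Let $\Omega=\Ch(T)\times B$ be the space of pointed charts. We say that $(h,z)$
lies over the point $h(z)$. An arrow $\gamma\in\G$ \emph{acts on} $(h,z)$ if there
is $a\in\Ch(\G)$ with $s(a)=h$ and $a(z)=\gamma$. This $a$ is unique, and we put
$\gamma(h,z)=(r(a),z)$.

Fix a closed subgroup $S\subset GL_q(\R)$, a $\G$-invariant continuous principal
$S$-subbundle $Q\subset\Fr$, and a closed amenable subgroup $P\subset S$. Let
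\begin{equation}\label{eq:Y}
\pi:Y=Q/P\longrightarrow T .
\end{equation}
Both $\Fr$ and $\Fl$ are of this form. The next proposition needs no hypothesis on
the small holonomy.

\begin{proposition}\label{prop:charts}
Let $K\subset\G\ltimes Y$ be compact and $\eta>0$. There are probability measures
$m^y$ on $\Omega$, Borel in $y\in Y$ and carried by the pointed charts over
$\pi(y)$, with the following property. For every $(\gamma,y)\in K$, the arrow
$\gamma$ acts on $m^y$-almost every pointed chart, and
\[
\|\gamma m^y-m^{\gamma y}\|\le\eta .
\]
\end{proposition}

\begin{proof}
{\bf I. The case $Y=\Fr$.} Choose a complete Riemannian metric on $T$. For a frame
$p$ at $x$ put $e_p(z)=\exp_x(pz)$. Since $K$ is compact and $\G$ is \'etale,
there is $\rho_0>0$ such that the following hold on the ball $|z|<\rho_0$ for all
$(\gamma,p)\in K$.
\begin{itemize}
\item The maps $e_p$ and $e_{\gamma p}$ are immersions.
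\item There is a smooth map $\tilde e$ into $\G$ with $s\circ\tilde e=e_p$ and
$\tilde e(0)=\gamma$.
\item We have $r\circ\tilde e=e_{\gamma p}\circ f$ for a smooth map
$f=f_{\gamma,p}$ with $f(0)=0$, and the derivatives of $f$ of each order are
bounded uniformly over $K$.
\end{itemize}
By the definition of the action on frames, $Df(0)$ is the identity.

Let $\chi$ be smooth, supported in $|z|<1/2$ and equal to $1$ on $|z|\le2/5$. For
$0<\rho<\rho_0$ let $v_{\gamma,p}\in\X$ be the periodic extension of
\[
z\longmapsto\chi(z)\big(\rho^{-1}f_{\gamma,p}(\rho z)-z\big).
\]
By Taylor's formula $\|v_{\gamma,p}\|_r=O(\rho)$ for each $r$, uniformly over $K$.
So for small $\rho$ proposition \ref{prop:measure} applies to the set of all
$v_{\gamma,p}$. It gives a measure $m$ on $\D_{1/10}$ with
$\|[v_{\gamma,p}]_*m-m\|\le\eta$ for all $(\gamma,p)\in K$. We also have
$\|v_{\gamma,p}\|_0\le1/10$.

Let $p$ be the source or the range of an element of $K$, and let $k\in\D_{1/5}$.
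Then
\[
\omega_p(k):=\big(e_p\circ(\rho k)|_B,\ k^{-1}(0)\big)
\]
is a pointed chart over $\pi(p)$. Put $m^p=(\omega_p)_*m$. For the remaining
frames make any Borel choice of $m^p$.

Now let $(\gamma,p)\in K$, $v=v_{\gamma,p}$ and $k\in\D_{1/10}$. Then $\chi=1$ on
$k(B)$. The chart $a=\tilde e\circ(\rho k)|_B$ of $\G$ satisfies
\[
s(a)=e_p\circ(\rho k)|_B,\qquad
r(a)=e_{\gamma p}\circ(\rho\,[v]\circ k)|_B,\qquad a(k^{-1}(0))=\gamma .
\]
Moreover $[v]\circ k\in\D_{1/5}$ and $[v](0)=0$. So $\gamma$ acts on
$\omega_p(k)$, and
\[
\gamma\,\omega_p(k)=\omega_{\gamma p}([v]\circ k).
\]
Therefore $\gamma m^p=(\omega_{\gamma p})_*[v]_*m$, which is within $\eta$ of
$m^{\gamma p}$.

\smallskip
{\bf II. The general case.} The principal $P$-bundle $Q\to Y$ is locally trivial.
So it has a Borel section $\sigma$ taking compact sets to relatively compact sets.
Define $c(\gamma,y)\in P$ by $\gamma\sigma(y)=\sigma(\gamma y)c(\gamma,y)$. The
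set $c(K)$ is relatively compact, since $P$ acts properly on $Q$. As $P$ is
amenable, there is a compactly supported probability measure $\vartheta$ on $P$
with $\|c\vartheta-\vartheta\|\le\eta/2$ for all $c\in c(K)$.

Apply case I, with $\eta/2$, to the closure in $\G\ltimes\Fr$ of the set of all
$(\gamma,\sigma(y)b)$ with $(\gamma,y)\in K$ and
$b\in\operatorname{supp}\vartheta$. Put
\[
m^y:=\int_Pm^{\sigma(y)b}\,d\vartheta(b).
\]
For $(\gamma,y)\in K$ the measure $\gamma m^y$ is within $\eta/2$ of
$\int m^{\sigma(\gamma y)c(\gamma,y)b}\,d\vartheta(b)$, and the latter is within
$\eta/2$ of $m^{\gamma y}$.
\end{proof}

\subsection{The main theorem}

\begin{proposition}\label{prop:amenable}
If $\G$ has amenable small holonomy, then $\G\ltimes Y$ is amenable for every
bundle $Y=Q/P$ as in \eqref{eq:Y}.
\end{proposition}

\begin{proof}
By lemma \ref{lem:glue}, $\Ch(\G)$ has families $\lambda_n$ whose defect tends to
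zero. For $\omega=(h,z)\in\Omega$ let $\xi_n^\omega$ be the image of
$\lambda_n^h$ under evaluation at $z$. It is a probability measure on $\G^{h(z)}$.
If $\gamma$ acts on $\omega$ through $a\in\Ch(\G)$, then
\[
\|\gamma\xi_n^\omega-\xi_n^{\gamma\omega}\|\le\partial\lambda_n(a)\longrightarrow0.
\]
Given $K$ and $\eta$, take $m^y$ from proposition \ref{prop:charts}, and define
families on $\G\ltimes Y$ by $\nu_n^y=\int\xi_n^\omega\,dm^y(\omega)$. For
$(\gamma,y)\in K$ we have
\[
\partial\nu_n(\gamma,y)\le
\int\|\gamma\xi_n^\omega-\xi_n^{\gamma\omega}\|\,dm^y(\omega)
+\|\gamma m^y-m^{\gamma y}\|.
\]
By dominated convergence, $\limsup_n\partial\nu_n\le\eta$ on $K$. Since
$\partial\nu_n\le2$, Fatou's lemma gives
$\limsup_n\int\partial\nu_n\,d\mu\le\eta$ for every probability measure $\mu$ on
$K$. So condition (c) of proposition \ref{prop:ADR} holds.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:A}]
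Proposition \ref{prop:amenable} gives (i)$\Rightarrow$(iii). Pulling families back
along the equivariant map $\Fr\to\Fl$ gives (iii)$\Rightarrow$(ii). The last
assertion is lemma \ref{lem:examples}(1).

Assume (ii), and take families $\nu_n$ on $\G\ltimes\Fr$ whose defect tends to
zero. A chart $h$ defines the frame $p(h)=Dh(0)$. If $b\in\Ch(\G)$ goes from $h$ to
$h'$, then $b(0)p(h)=p(h')$. A countable cover of $\G$ by bisections gives a Borel
map $\iota:\G\to\mathbb N$ which is injective on each source fibre.

Let $g\in\G^{h(0)}$. As $a$ runs through $\Ch(\G)^h$, the arrows $a(0)^{-1}g$ lie
in one source fibre, and they are distinct by uniqueness of lifts. Let $A_h(g)$ be
the $a$ which minimizes $\iota(a(0)^{-1}g)$. For $b$ as above we have
$(ba)(0)^{-1}b(0)g=a(0)^{-1}g$, and hence $A_{h'}(b(0)g)=b\,A_h(g)$. So the
families $\lambda_n^h=(A_h)_*\nu_n^{p(h)}$ satisfy
\[
\partial\lambda_n(b)\le\partial\nu_n(b(0),p(h))\longrightarrow0.
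\]
Thus $\Ch(\G)$ is Borel amenable, which gives (i).
\end{proof}

\subsection{Groups of diffeomorphisms}

We use the following result of Ozawa \cite[Proposition 11]{Oz}. Let $Y$ be a
compact $\Gamma$-space, and $Z$ a countable $\Gamma$-set with exact stabilizers.
Suppose that for every finite $F\subset\Gamma$ and $\eta>0$ there is a Borel map
$y\mapsto\mu_y\in\operatorname{Prob}(Z)$ with
$\|\gamma\mu_y-\mu_{\gamma y}\|\le\eta$ for all $\gamma\in F$ and $y\in Y$. Then
$\Gamma$ acts amenably on $Y\times\beta\Gamma$, and so is exact.

\begin{proof}[Proof of theorem \ref{thm:C}]
Part (1) follows from lemma \ref{lem:examples}(2) and theorem \ref{thm:A}. In part
(2), one direction holds because subgroups of exact groups are exact.

Suppose that the small subgroups are exact. By lemma \ref{lem:small} we can cover
$\Ch(T)$ by open sets $V_1,V_2,\dots$ and find exact subgroups $\Lambda_i$ such
that $\gamma V_i\cap V_i\neq\emptyset$ implies $\gamma\in\Lambda_i$. Let
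$Z=\bigsqcup_i\Gamma/\Lambda_i$. Given a chart $h$, let $i$ be least such that
$\gamma^{-1}h\in V_i$ for some $\gamma$, and put $\zeta(h)=\gamma\Lambda_i$. This
coset does not depend on $\gamma$, and $\zeta:\Ch(T)\to Z$ is Borel and
equivariant.

The bundle $\Fl$ is compact. Apply proposition \ref{prop:charts} with
$K=F\times\Fl$, and let $\mu_y$ be the image of $m^y$ under
$(h,z)\mapsto\zeta(h)$. These measures satisfy Ozawa's hypothesis. Finally, for a
locally discrete action the small subgroups are trivial.
\end{proof}

\section{The twisted Baum--Connes map}

For a $\G$-algebra $A$ let
\[
\mu_A:K^{top}_*(\G;A)\longrightarrow K_*(A\rtimes_r\G)
\]
be the assembly map \cite{Tu3}. It is natural in $A$ for the morphisms of Le Gall's
category $KK^\G$ \cite{LG}, and it is compatible with Morita equivalence of
groupoids. A twisting $\alpha$ defines an equivariant bundle of algebras of compact
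operators. If $A_\alpha$ is its algebra of sections, the twisted algebra is Morita
equivalent to $A_\alpha\rtimes_r\G$, see \cite{TXL}, and $\mu_\alpha$ is by
definition $\mu_{A_\alpha}$.

We use the following known results.
\begin{enumerate}[(F1)]
\item If $\K\rightrightarrows Y$ is amenable, then $C_0(Y)$ is a retract in
$KK^\K$ of a proper $\K$-algebra \cite[Th\'eor\`eme 9.3]{Tu2}.
\item The assembly map is bijective for proper coefficient algebras
\cite{Tu1,BP}.
\item If $\G$ acts amenably on a space $Z$ whose anchor map $Z\to T$ is proper and
has a continuous section, then $\mu_A$ is split injective for every $A$ \cite{BP}.
\item Let $S$ be a Lie group with finitely many components and maximal compact
subgroup $S_c$, and let $\PP=C_0(T^*(S/S_c))$. Kasparov's Dirac element
$\mathsf D\in KK^S(\PP,\C)$ induces a map
$K_*((B\otimes\PP)\rtimes_rS)\to K_*(B\rtimes_rS)$ for each $S$-algebra $B$. This
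map is the assembly map of $S$ with coefficients in $B$ \cite{Ka,MN}.
\item A stable, split exact, homotopy invariant functor from $S$-algebras to an
additive category extends uniquely to $KK^S$. Every morphism of $KK^S$ is a
composite of equivariant $*$-homomorphisms and inverses of such, so natural
transformations extend too \cite[Section 6]{Me}.
\end{enumerate}

\begin{proposition}\label{prop:exact}
If $\G$ has amenable small holonomy, then $A_\alpha\rtimes_r\G$ is exact for every
twisting $\alpha$, and $\mu_A$ is split injective for every $A$.
\end{proposition}

\begin{proof}
The map $\pi:\Fl\to T$ is proper and onto. So $A_\alpha$ embeds equivariantly in
$\pi^*A_\alpha$, and $A_\alpha\rtimes_r\G$ embeds in
$\pi^*A_\alpha\rtimes_r(\G\ltimes\Fl)$. The latter is the crossed product of a
nuclear algebra by an amenable \'etale groupoid, so it is nuclear \cite{Ta}. Its
subalgebras are exact.

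Let $Z\to T$ be the bundle of probability measures on the fibres of $\Fl$. It is
locally trivial with compact fibre. A Riemannian metric gives a continuous
section, namely the rotation invariant measure on each fibre. Let $K\subset\G$ be
compact, and let $\nu$ be a family on $\G\ltimes\Fl$ with defect at most $\eta$
over $K$. Then $z\mapsto\int\nu^y\,dz(y)$ is a family on $\G\ltimes Z$ with defect
at most $\eta$ over $K$. So $\G\ltimes Z$ is amenable, and (F3) applies.
\end{proof}

\begin{proposition}\label{prop:BC}
Let $\G$ have amenable small holonomy and preserve a principal $S$-subbundle
$Q\subset\Fr$, where $S$ is closed and has finitely many components. If $S$
satisfies the Baum--Connes conjecture with coefficients, so does $\G$.
\end{proposition}

\begin{proof}
Fix a $\G$-algebra $A$. By proposition \ref{prop:exact} it is enough to show that
$\mu_A$ is onto.

\smallskip
{\bf I. Passing to $S$.} Let $A_Q$ be the pullback of $A$ to $Q$. For an
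$S$-algebra $D$, the algebra $A_Q\otimes_{\max}D$ carries commuting actions of
$\G$ and $S$, and $S$ acts freely and properly on the base $Q$. Let $A[D]$ be the
generalized fixed point algebra for $S$. It is a $\G$-algebra. Over an open set
$U\subset T$ on which $Q$ is trivial it is $A|_U\otimes_{\max}D$, and $A[\C]=A$.
The functor $D\mapsto A[D]\in KK^\G$ is stable, split exact and homotopy invariant.
By (F5) it extends to $KK^S$.

By proposition \ref{prop:amenable} with $P$ trivial, $\G\ltimes Q$ is amenable. So
its full and reduced crossed products agree. Put $B=A_Q\rtimes(\G\ltimes Q)$, which
is an $S$-algebra. Then
\[
(A_Q\otimes_{\max}D)\rtimes_r\G\cong B\otimes_{\max}D .
\]
The algebra $A[D]$ is $\G$-equivariantly Morita equivalent to
$(A_Q\otimes_{\max}D)\rtimes_rS$. Taking the two commuting reduced crossed products
in either order, we obtain
\begin{equation}\label{eq:morita}
K_*(A[D]\rtimes_r\G)\cong K_*((B\otimes_{\max}D)\rtimes_rS).
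\end{equation}
This isomorphism is natural for equivariant $*$-homomorphisms in $D$, and hence
for morphisms of $KK^S$ by (F5). Apply it to $\mathsf D$. By (F4) and the
hypothesis on $S$, the map
\begin{equation}\label{eq:dirac}
A[\mathsf D]_*:K_*(A[\PP]\rtimes_r\G)\longrightarrow K_*(A\rtimes_r\G)
\end{equation}
is an isomorphism.

\smallskip
{\bf II. The amenable part.} Let $Y=Q/S_c=Q\times_S(S/S_c)$. Then $A[\PP]$ is a
$\G\ltimes Y$-algebra, and $\G\ltimes Y$ is amenable by proposition
\ref{prop:amenable}. Tensoring the retraction of (F1) with $A[\PP]$ over $Y$, we
see that $A[\PP]$ is a retract in $KK^{\G\ltimes Y}$ of a proper algebra. A proper
$\G\ltimes Y$-algebra is also a proper $\G$-algebra, so the same holds in $KK^\G$.
By (F2) and naturality, $\mu_{A[\PP]}$ is bijective.

Finally, naturality gives
\[
\mu_A\circ A[\mathsf D]_*=A[\mathsf D]_*\circ\mu_{A[\PP]}.
\]
The right hand side is onto by \eqref{eq:dirac}, so $\mu_A$ is onto.
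\end{proof}

\begin{proof}[Proof of theorem \ref{thm:B}]
The restriction $\G$ of $G$ to a complete transversal is a Hausdorff \'etale Lie
groupoid Morita equivalent to $G$. It has amenable small holonomy, by assumption
or by lemma \ref{lem:examples}(1). Parts (1) and (2) follow from propositions
\ref{prop:exact} and \ref{prop:BC}.

In part (3) the structure group is, respectively, $GL_q(\R)$ with $q\le2$;
$GL_1(\C)$ or $GL_2(\C)$; $\R_{>0}\times O(q)$; or the stabilizer in $GL_3(\R)$ of
a line or a plane. In the first three cases it has the Haagerup property, so it
satisfies the conjecture with coefficients by Higson and Kasparov \cite{HK}. In the
last case it is an extension of $GL_2(\R)\times GL_1(\R)$ by $\R^2$. Preimages of
compact subgroups of the quotient are amenable, so the conjecture with
coefficients follows from \cite{HK} and the extension theorem of Chabert and
Echterhoff \cite{CE}.
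\end{proof}

\begin{remark}[Multiplicative structures]
Let $M$ be the unit space of $G$. The Kasparov product over $M$ gives pairings
\[
KK^G_*(C_0(M),A_\alpha)\times K_*(C^*_r(G,\beta))\longrightarrow
K_*(C^*_r(G,\alpha+\beta)),
\]
and similar pairings on $K^{top}_*$. The assembly maps intertwine them by
naturality. In the cases of theorem \ref{thm:B}(3) they therefore identify the two
total twisted groups together with these operations. We do not use the product of
geometric cycles of \cite{BCV}. It is given by a fibre product of cocompact proper
spaces, which need not be cocompact when the groupoid is not proper, as the action
of $\Z$ on itself shows.
\end{remark}

\section{Examples and the scope of the hypotheses}\label{sec:limits}

\begin{example}[Projective actions]
Let $\Gamma\subset PGL_{q+1}(\R)$ be countable and act on $\R P^q$. The bundle
$\Fl$ is the variety of full flags of $\R^{q+1}$. A projective map is determined,
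continuously, by its values at $q+2$ points in general position. So the groups
$\Gamma_\U$ of \eqref{eq:GammaU} lie in the identity component of
$\overline\Gamma$ when $\U$ is small. If this component is solvable, theorem
\ref{thm:C}(1) says that $\Gamma$ acts amenably on the flag variety. This is the
classical statement recalled in the introduction.
\end{example}

\begin{example}[Invariant measures]
An amenable action of a non amenable group has no invariant probability measure.
So a non amenable, locally discrete group of diffeomorphisms of a closed manifold
preserves no probability measure on $\Fl$. In particular it cannot preserve both a
probability measure on the manifold and a measurable conformal structure.
\end{example}

The hypothesis on the small holonomy is a real restriction. A free subgroup of rank
two in $SO(3)$ acts on the sphere and preserves a probability measure on $\Fl$. So
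the conditions of theorem \ref{thm:A} fail for this action. Theorem
\ref{thm:C}(2) still applies to it, but our proof of theorem \ref{thm:B} does not.
We do not know whether theorem \ref{thm:B} holds without that hypothesis.

The restriction on the codimension is tied to a well known problem. A discrete
subgroup $\Gamma\subset GL_q(\R)$ acts on $\R^q$ in a locally discrete way, and
$\Gamma\ltimes\R^q$ is Morita equivalent to the holonomy groupoid of a suspension
foliation. Taking coefficients supported at the origin, we see that the conjecture
with coefficients for this foliation implies it for $\Gamma$. So extending theorem
\ref{thm:B}(3) to all locally discrete foliations of codimension three would prove
the conjecture with coefficients for $SL_3(\Z)$. To our knowledge this is open,
although the conjecture without coefficients has recently been proved for
cocompact lattices of any rank \cite{MTY}. Conversely, by theorem \ref{thm:B}(2),
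the conjecture with coefficients for $GL_q(\R)$ would settle it for every locally
discrete foliation of codimension $q$ with Hausdorff holonomy groupoid.

\begin{thebibliography}{99}

\bibitem{ADR} C.~Anantharaman-Delaroche and J.~Renault.
\emph{Amenable groupoids}. Monogr. Enseign. Math. 36, Geneva, 2000.

\bibitem{BCV} N.~B\'arcenas, P.~Carrillo Rouse and M.~Vel\'asquez.
Multiplicative structures and the twisted Baum--Connes assembly map.
\emph{Trans. Amer. Math. Soc.} 369, 2017.

\bibitem{BP} C.~B\"onicke and V.~Proietti.
Categorical approach to the Baum--Connes conjecture for \'etale groupoids.
\emph{J. Inst. Math. Jussieu} 23, 2024.

\bibitem{CG} Y.~Carri\`ere and \'E.~Ghys.
Relations d'\'equivalence moyennables sur les groupes de Lie.
\emph{C. R. Acad. Sci. Paris} 300, 1985.

\bibitem{CW} P.~Carrillo Rouse and B.-L.~Wang.
Geometric Baum--Connes assembly map for twisted differentiable stacks.
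\emph{Ann. Sci. \'Ecole Norm. Sup.} 49, 2016.

\bibitem{CE} J.~Chabert and S.~Echterhoff.
Permanence properties of the Baum--Connes conjecture.
\emph{Doc. Math.} 6, 2001.

\bibitem{Co1} A.~Connes.
A survey of foliations and operator algebras.
\emph{Proc. Sympos. Pure Math.} 38, Part I, 1982.

\bibitem{Co2} A.~Connes.
Cyclic cohomology and the transverse fundamental class of a foliation.
In \emph{Geometric methods in operator algebras}, Pitman Res. Notes 123, 1986.

\bibitem{DT} J.~Deng and G.~Tian.
Higher-order derivatives and their applications to diffeomorphism groups.
arXiv:2610.40062.

\bibitem{Gh} \'E.~Ghys.
Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e.
\emph{Bol. Soc. Brasil. Mat.} 24, 1993.

\bibitem{GWY} S.~Gong, J.~Wu and G.~Yu.
The Novikov conjecture, the group of volume preserving diffeomorphisms and
Hilbert--Hadamard spaces. \emph{Geom. Funct. Anal.} 31, 2021.

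\bibitem{GHW} E.~Guentner, N.~Higson and S.~Weinberger.
The Novikov conjecture for linear groups.
\emph{Publ. Math. IH\'ES} 101, 2005.

\bibitem{Ha} R.~S.~Hamilton.
The inverse function theorem of Nash and Moser.
\emph{Bull. Amer. Math. Soc.} 7, 1982.

\bibitem{HK} N.~Higson and G.~Kasparov.
$E$-theory and $KK$-theory for groups which act properly and isometrically on
Hilbert space. \emph{Invent. Math.} 144, 2001.

\bibitem{HLS} N.~Higson, V.~Lafforgue and G.~Skandalis.
Counterexamples to the Baum--Connes conjecture.
\emph{Geom. Funct. Anal.} 12, 2002.

\bibitem{Ho} L.~H\"ormander.
The boundary problems of physical geodesy.
\emph{Arch. Rational Mech. Anal.} 62, 1976.

\bibitem{Ka} G.~Kasparov.
Equivariant $KK$-theory and the Novikov conjecture.
\emph{Invent. Math.} 91, 1988.

\bibitem{Ke} A.~S.~Kechris.
\emph{Classical descriptive set theory}. Springer, 1995.

\bibitem{LG} P.-Y.~Le Gall.
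Th\'eorie de Kasparov \'equivariante et groupo\"\i des. I.
\emph{$K$-Theory} 16, 1999.

\bibitem{MTY} Q.~Ma, S.~Tiwari and G.~Yu.
Decay rate and the Baum--Connes conjecture for high rank cocompact lattices.
arXiv:2612.24252.

\bibitem{Me} R.~Meyer.
Equivariant Kasparov theory and generalized homomorphisms.
\emph{$K$-Theory} 21, 2000.

\bibitem{MN} R.~Meyer and R.~Nest.
The Baum--Connes conjecture via localisation of categories.
\emph{Topology} 45, 2006.

\bibitem{OAI} OpenAI.
An irrational-trace counterexample to reduced Baum--Connes.
Preprint, github.com/openai/math, 2026.

\bibitem{Oz} N.~Ozawa.
Boundary amenability of relatively hyperbolic groups.
\emph{Topology Appl.} 153, 2006.

\bibitem{Sh1} E.~T.~Shavgulidze.
A measure that is quasi-invariant with respect to the action of a group of
diffeomorphisms of a finite-dimensional manifold.
\emph{Dokl. Akad. Nauk SSSR} 303, 1988.

\bibitem{Sh2} E.~T.~Shavgulidze.
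Amenability of discrete subgroups of the group of diffeomorphisms of the circle.
\emph{Russ. J. Math. Phys.} 16, 2009.

\bibitem{Ta} T.~Takeishi.
On nuclearity of $C^*$-algebras of Fell bundles over \'etale groupoids.
\emph{Publ. Res. Inst. Math. Sci.} 50, 2014.

\bibitem{Tu1} J.-L.~Tu.
La conjecture de Novikov pour les feuilletages hyperboliques.
\emph{$K$-Theory} 16, 1999.

\bibitem{Tu2} J.-L.~Tu.
La conjecture de Baum--Connes pour les feuilletages moyennables.
\emph{$K$-Theory} 17, 1999.

\bibitem{Tu3} J.-L.~Tu.
The Baum--Connes conjecture for groupoids.
In \emph{$C^*$-algebras (M\"unster, 1999)}, Springer, 2000.

\bibitem{TXL} J.-L.~Tu, P.~Xu and C.~Laurent-Gengoux.
Twisted $K$-theory of differentiable stacks.
\emph{Ann. Sci. \'Ecole Norm. Sup.} 37, 2004.

\bibitem{Zi} R.~J.~Zimmer.
Amenable actions and dense subgroups of Lie groups.
\emph{J. Funct. Anal.} 72, 1987.

\end{thebibliography}
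\end{document}
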